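# An almost linear bound on the correlation energy of arbitrary molecules and solids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ electrons in the field of any number of fixed nuclei of total charge $Z\ge N$. We prove that the Hartree–Fock energy exceeds the Schrödinger ground state energy by at most $CZ\log^C(2+\kappa)$, where $\kappa$ is the largest nuclear charge in a unit ball and $C$ is universal. Nothing is assumed about the charges or the positions of the nuclei. The bound therefore applies to every molecular geometry, to compressed matter and in the thermodynamic limit.

## 1 Introduction

This paper concerns the ground state energy $E_N$ of the Hamiltonian

$$H_N=\sum_{i=1}^N\Big(-\Delta_i-\sum_{j=1}^K\frac{Z_j}{|x_i-R_j|}\Big)+\sum_{i<i'}\frac1{|x_i-x_{i'}|}\tag{1.1}$$

on $\bigwedge^NL^2(\mathbb R^3;\mathbb C^2)$. It describes $N$ electrons and $K$ nuclei of charges $Z_j>0$. Restricting the variational principle to Slater determinants gives the Hartree–Fock energy $E_N^{\rm HF}\ge E_N$. The difference is the *correlation energy*.

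*Expected size.* A nucleus of large charge $z$ contributes $z^{7/3}$ to the Thomas–Fermi energy and $z^{5/3}$ to the exchange energy. Formal computations put its correlation energy at order $z\log z$ [17], and the same behaviour is conjectured for molecules and solids [6]. One thus expects an error nearly linear in the nuclear charge, with constants that depend neither on the size nor on the shape of the system.

*State of the art.* Lieb's variational principle [18] and the Lieb–Oxford inequality [19] bound the correlation energy by $C\int\rho^{4/3}$, with $\rho$ the ground state density. This bound is uniform in the nuclei, but it has the size of the exchange energy. Bach [1, 2] obtained $O(Z^{5/3-\delta})$, with a small $\delta>0$, for atoms and for molecules with a fixed number of nuclei that are not too close. Graf and Solovej [15] gave another proof, which also gains a small power for jellium. See [27] for a recent use of these estimates.

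More precise results exist for translation invariant gases. The correlation energy has been computed in the mean-field regime on a torus [4, 8], and an upper bound on the energy of a dense gas in the thermodynamic limit is proved in [3]. There the orbitals are plane waves. For (1.1) they are not explicit, and the Fermi level may be highly degenerate.

*Notation and main result.* Let

$$\mathfrak n=\sum_jZ_j\delta_{R_j},\qquad Z=\sum_jZ_j,\qquad \kappa=\sup_x\mathfrak n(B(x,1)),$$

and let $N\le Z$. Lieb and Simon [20] proved that for $N<Z+1$ the Hartree–Fock problem has a minimizer, and that its orbitals are eigenfunctions for the $N$ lowest eigenvalues of the Fock operator, none of which is positive. Fix a minimizer. Let $\gamma$ be the projection onto its orbitals, $\rho$ its density and $\mu\le0$ the highest occupied eigenvalue. Set $\gamma^\perp=1-\gamma$ and

$$W=(\mathfrak n-\rho)*|\cdot|^{-1}+\mu,\qquad X(x,y)=\frac{\gamma(x,y)}{|x-y|},\qquad h=-\Delta-W-X .$$

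Then $h$ is self-adjoint on $H^2$, is bounded below, commutes with $\gamma$, and satisfies $h\gamma\le0\le h\gamma^\perp$. For a normalized state $\Psi$ with one-particle density matrix $\Gamma$, the operator

$$\mathcal G=\gamma^\perp\Gamma\gamma^\perp+\gamma(1-\Gamma)\gamma$$

describes the excited electrons and the holes. It satisfies $0\le\mathcal G\le1$ and $\operatorname{tr}\mathcal G\le 2N$.

**Theorem 1.1.** *There is a universal constant $C$ such that, for all $K$, $Z_j$, $R_j$, all $N\le Z$ and every normalized $\Psi$ of finite kinetic energy,*

$$\langle\Psi,H_N\Psi\rangle\ge E_N^{\rm HF}+\tfrac12\operatorname{tr}|h|\mathcal G-CZ\log^C(2+\kappa).\tag{1.2}$$

*In particular,*

$$0\le E_N^{\rm HF}-E_N\le CZ\log^C(2+\kappa).\tag{1.3}$$

We add three comments.

- Since $\kappa\le Z$, the exponent $5/3-\delta$ is replaced by $1$, up to logarithms, for all molecules.
- For bulk matter $\kappa$ does not grow with the sample, so (1.3) is extensive.
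- We obtain the predicted power of $Z$. We do not obtain the predicted power of the logarithm or its coefficient.

*Strategy.* We write the Coulomb potential as a superposition over balls, following Fefferman and de la Llave [11] in a smooth form [16]. Bach used this decomposition in [1]. From Porta, Rademacher, Saffirio and Schlein [23] and Saffirio [25], who treat dynamics, we take the central idea: the singularity at small radii $r$ is absorbed by a commutator estimate for the localizing function that is sharp in $r$. In those works the underlying semiclassical bound is an assumption. Here we prove the estimate we need for the Hartree–Fock minimizer (Proposition 2.9).

Space is divided into cells, with a stopping radius as in [10, 26]. A cell of radius $\ell$ contains a charge of order $\omega=\ell^{-3}$, and we show that it contributes at most $\omega$ times a power of the logarithm. Excitations of energy above $\omega$ are treated by a many-body form of the energy shell method of Rumin [24] and Frank, Lewin, Lieb and Seiringer [14]. The others are treated by positivity.

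Both steps need bounds on spectral windows of $h$. Such bounds underlie the commutator estimates of [13, 7], for regular potentials. In our case $\Delta W$ is merely a measure. We prove a weighted $L^2$ bound (Proposition 2.8) with Morawetz multipliers [22], integrated over their centre as in [9]. Turning points are handled with the truncation estimate of [5].

*Plan of the paper.* Section 2 contains the auxiliary estimates and Section 3 the proof of Theorem 1.1. Section 4 applies the theorem to molecules, crystals and continuous backgrounds.

## 2 Auxiliary lemmas and propositions

The letters $C,c$ denote positive universal constants. A dyadic number is an integer power of $2$. We write $\rho_A$ for the density of an operator $A\ge0$, and $|A(x,y)|$ for the Hilbert–Schmidt norm in spin space. We use Hardy's inequality $\||\cdot-y|^{-1}v\|\le2\|\nabla v\|$ and the Lieb–Thirring inequality $\operatorname{tr}(-\Delta A)\ge c\int\rho_A^{5/3}$ for $0\le A\le1$ [21].

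*The many-body reduction.* Fix $\Psi$, write $\langle\cdot\rangle$ for expectations in $\Psi$, and set

$$\widehat A=d\Gamma(A)-\operatorname{tr}(\gamma A),\qquad d\Gamma(A)=\sum_iA_i .$$

Fix a nonzero radial $\chi_0\in C_c^\infty(B(0,1))$ with $0\le\chi_0\le1$, and let $\chi_{r,z}=\chi_0((\cdot-z)/r)$. By scaling,

$$\frac1{|x-y|}=\int\chi_{r,z}(x)\chi_{r,z}(y)\,d\nu,\qquad d\nu=c\,r^{-5}dr\,dz .\tag{2.1}$$

For a real function $\chi$, put $n=\int\chi\rho$ and

$$\mathcal I(\chi)=\big\langle d\Gamma(\chi)^2-d\Gamma(\chi^2)-2n\,d\Gamma(\chi)+2d\Gamma(\chi\gamma\chi)\big\rangle+n^2-\operatorname{tr}(\gamma\chi\gamma\chi).\tag{2.2}$$

**Lemma 2.1.** *With $\Sigma=\gamma^\perp-\gamma$,*

$$\mathcal I(\chi)=\|\widehat\chi\Psi\|^2-\|\gamma^\perp\chi\gamma\|_{\rm HS}^2-\langle\widehat{\chi\Sigma\chi}\rangle,\tag{2.3}$$

$$\langle H_N\rangle-E_N^{\rm HF}=\operatorname{tr}|h|\mathcal G+\frac12\int\mathcal I(\chi_{r,z})\,d\nu .\tag{2.4}$$

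*Proof.* Inserting $d\Gamma(\chi)=\widehat\chi+n$ in (2.2) gives (2.3). By (2.1), the terms of (2.2) integrate to the pair interaction, the direct and exchange potentials, and the direct and exchange energies. These integrals converge absolutely. Hence the left side of (2.4) equals $\operatorname{tr}h(\Gamma-\gamma)+\frac12\int\mathcal I\,d\nu$, where $\mu$ drops out because $\operatorname{tr}\Gamma=\operatorname{tr}\gamma$. Finally, $\operatorname{tr}h(\Gamma-\gamma)=\operatorname{tr}|h|\mathcal G$. ∎

For dyadic $e\ge1$ define

$$P_e=\mathbf 1(|h|\le e),\qquad P_e^\pm=\mathbf 1(e/2<\pm h\le e),\qquad \rho_e=\rho_{P_e}.$$

The excitation energy in a set $\Omega\subset\mathbb R^3$ is measured by

$$\mathsf E(\Omega)=\sum_{e,\pm}e\,\|\mathbf 1_\Omega P_e^\pm\mathcal G^{1/2}\|_{\rm HS}^2,\qquad \mathsf E(\mathbb R^3)\le2\operatorname{tr}|h|\mathcal G.\tag{2.5}$$

If $\Pi$ is a sum of shells $P_{e'}^\pm$ with $e'\ge e$, the triangle inequality and a geometric series give

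$$\|\mathbf 1_\Omega\Pi\,\mathcal G^{1/2}\|_{\rm HS}^2\le Ce^{-1}\mathsf E(\Omega).\tag{2.6}$$

Let $T$ be Hilbert–Schmidt and $S$ bounded. Then

$$\begin{aligned}\|\widehat{TS}\,\Psi\|&\le\|T\|_{\rm HS}\|S\mathcal G^{1/2}\|_{\rm HS}&&\text{if }S=S\gamma^\perp,\\ \|\widehat{S^*T}\,\Psi\|&\le\|T\|_{\rm HS}\|S\mathcal G^{1/2}\|_{\rm HS}&&\text{if }S=S\gamma.\end{aligned}\tag{2.7}$$

Indeed, in an orthonormal basis $(u_j)$ the two operators are $\sum_ja^*(Tu_j)a(S^*u_j)$ and $-\sum_ja(T^*u_j)a^*(S^*u_j)$. Use $\|a(u)\|=\|u\|$ on the left factors and apply the Cauchy–Schwarz inequality.

Given a dyadic $e_0\ge1$, let $\Pi_-=\mathbf 1(h<-e_0)$, $\Pi_0=P_{e_0}$ and $\Pi_+=\mathbf 1(h>e_0)$. Define

$$\beta=\Pi_-\chi\Pi_0+\Pi_-\chi\Pi_++\Pi_0\chi\Pi_+,\qquad J=\iint\chi(x)\chi(y)|P_{e_0}(x,y)|^2dx\,dy.\tag{2.8}$$

**Lemma 2.2.** *Let $0\le\chi\le1$ be supported in a ball $B$. Then*

1. $\mathcal I(\chi)\ge-2n\int\chi\rho_\Gamma$,
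2. $\mathcal I(\chi)\ge-C\|\gamma^\perp\chi\gamma\|_{\rm HS}^2-C\int\chi^2\rho_{\mathcal G}$,
3. $\mathcal I(\chi)\ge-CJ-Ce_0^{-1}\mathsf E(B)-4\|\widehat\beta\Psi\|^2-2\|\beta\|_{\rm HS}\|\widehat\beta\Psi\|$.

*Proof.* (1) In (2.2), the operators $d\Gamma(\chi)^2-d\Gamma(\chi^2)$ and $d\Gamma(\chi\gamma\chi)$ are nonnegative. So is the number $n^2-\operatorname{tr}(\gamma\chi\gamma\chi)$.

(2) Drop the first term of (2.3), and split $\chi\Sigma\chi$ into blocks with respect to $\gamma$. The diagonal blocks contribute at most $\int\chi^2\rho_{\mathcal G}$. To the block

$$\gamma\chi\Sigma\chi\gamma^\perp=(\gamma\chi\gamma^\perp)(\chi\gamma^\perp)-(\gamma\chi)(\gamma\chi\gamma^\perp)$$

apply (2.7). The remaining block is its adjoint.

(3) Let $\alpha=\chi-\beta$. Then $\widehat\chi=\widehat\alpha+\widehat\beta$ and $\widehat\alpha=\widehat\alpha^{\,*}+\widehat\beta^{\,*}-\widehat\beta$. Moreover,

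$$\|\widehat\alpha\Psi\|^2=\|\widehat\alpha^{\,*}\Psi\|^2+\langle d\Gamma([\alpha^*,\alpha])\rangle,\qquad \|\widehat\beta^{\,*}\Psi\|^2\le\|\widehat\beta\Psi\|^2+\|\beta\|_{\rm HS}^2 .$$

The inequality holds because $d\Gamma([\beta,\beta^*])\le d\Gamma(\beta\beta^*)\le\operatorname{tr}\beta\beta^*$. Expanding $\|\widehat\chi\Psi\|^2$ and completing the square in $\widehat\alpha^{\,*}\Psi$, we get

$$\|\widehat\chi\Psi\|^2\ge\langle d\Gamma([\alpha^*,\alpha])\rangle-4\|\widehat\beta\Psi\|^2-2\|\beta\|_{\rm HS}\|\widehat\beta\Psi\|.$$

Since $\gamma^\perp\beta\gamma=0$,

$$\operatorname{tr}\gamma[\alpha^*,\alpha]-\|\gamma^\perp\chi\gamma\|^2_{\rm HS}=-\|\gamma\Pi_0\chi\Pi_0\gamma^\perp\|_{\rm HS}^2\ge-J.$$

By (2.3) it remains to bound $\langle\widehat A\rangle$ for $A=[\alpha^*,\alpha]-\chi\Sigma\chi$. Order the indices as $-<0<+$. Then $\alpha=\sum_{i\ge j}\Pi_i\chi\Pi_j$, and block multiplication gives

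$$A=-\Pi_+\chi\Pi_+\chi\Pi_++\Pi_-\chi\Pi_-\chi\Pi_-+\sum_{i,j}\Pi_i\chi K_{ij}\chi\Pi_j,\qquad K_{ij}=(\mathbf 1_{i,j\le0}-\mathbf 1_{i,j\ge0}-\Sigma)\Pi_0 .$$

The first two terms contribute at least $-Ce_0^{-1}\mathsf E(B)$ by (2.6). The term $i=j=0$ has trace norm at most $2J$. For the others, $-2\Pi_0\le K_{ij}\le2\Pi_0$ gives $\|\chi^{1/2}K_{ij}\chi^{1/2}\|_{\rm HS}^2\le4J$. Apply (2.7) with $S=\chi^{1/2}\Pi_\pm$ to each such term or to its adjoint. By (2.6), it contributes at most $C(Je_0^{-1}\mathsf E(B))^{1/2}$ in absolute value. ∎

*Local bounds on the minimizer.* Write $\mathcal T(A)=\operatorname{tr}A^*(-\Delta)A$.

**Lemma 2.3.** *Let $\Pi$ be a projection commuting with $h$, with $h\Pi\le e\Pi$. Let $\zeta$ be a real Lipschitz function with compact support. Then $\|\zeta X\|_{\rm HS}^2\le4\mathcal T(\zeta\gamma)$ and*

$$\mathcal T(\zeta\Pi)\le\int\big(\zeta^2(W+e)+|\nabla\zeta|^2\big)\rho_\Pi+2\|\zeta\Pi\|_{\rm HS}\,\mathcal T(\zeta\gamma)^{1/2}.\tag{2.9}$$

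*If $\Pi\ge\gamma$, the last term is at most $\frac12\mathcal T(\zeta\Pi)+2\int\zeta^2\rho_\Pi$.*

*Proof.* The first claim is Hardy's inequality in $x$ for $\zeta(x)\gamma(x,y)$. For (2.9), sum the identity

$$\|\nabla(\zeta u)\|^2=\operatorname{Re}\langle\zeta^2u,(h+W+X)u\rangle+\||\nabla\zeta|u\|^2$$

over an orthonormal basis of the range of $\Pi$. All sums converge, since $\Pi$ maps $L^2$ boundedly into $H^2$. The last claim follows from $\mathcal T(\zeta\gamma)\le\mathcal T(\zeta\Pi)$. ∎

Let $\mathfrak m=\mathfrak n+\rho\,dx$. A *cell* is an open ball $B(x_0,\ell)$ with $\ell\le1$ and

$$\mathfrak m(B(x_0,\ell))\le\omega:=\ell^{-3}.$$

In a cell we write $B_t=B(x_0,t\ell)$. We denote by $\mathfrak q_0$ and $\mathfrak m_0$ the restrictions of $\mathfrak n-\rho$ and $\mathfrak m$ to $B_1$. Then

$$W=\mathfrak q_0*|\cdot|^{-1}+Y,\qquad Y\text{ harmonic in }B_1.$$

**Lemma 2.4.** *In every cell, $Y\le C\ell^{-4}$ on $B_{1/2}$.*

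*Proof.* Let $d(x)=\frac34\ell-|x-x_0|$, and let $y$ maximize $d^2Y$ on $\overline{B_{3/4}}$. We may assume that $A=Y(y)>0$. Then $Y\le4A$ on $B(y,d(y)/2)$. By the gradient estimate for the positive harmonic function $4A-Y$, we have $|Y-A|\le A/8$ on $B(y,s)$, where $s=c\,d(y)$. It suffices to prove $A\le C\ell^{-2}s^{-2}$.

Let $\zeta$ be an $L^2$-normalized bump at scale $s$, supported in $B(y,s)$ and with fixed spin. Put $u_\xi=\exp(i\xi\cdot x)\zeta$, where $|\xi|^2\le A/2$. Hardy's inequality gives

$$\|(W-Y)u_\xi\|\le C\omega/s,\qquad \|\mathbf 1_{B_1}Xu_\xi\|^2\le\int_{B_1}\rho(x)\int\frac{|\zeta(x')|^2}{|x-x'|^2}dx'dx\le C\omega/s^2.$$

Also $\|\mathbf 1_{B_1^c}X\mathbf 1_{B(y,s)}\|_{\rm HS}^2\le16\omega/\ell^2$. Hence

$$\|(h+A-\xi^2)u_\xi\|\le A/8+C(A^{1/2}s^{-1}+\ell^{-2}s^{-2}).$$

If $A\ell^2s^2$ exceeds a large constant, the right side is at most $A/4$. Since $h\gamma^\perp\ge0$, this gives $\|\gamma^\perp u_\xi\|\le1/2$. Integrating in $\xi$,

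$$cA^{3/2}\le\int\|\gamma u_\xi\|^2d\xi\le C\int|\zeta|^2\rho\le C\omega s^{-3},$$

which is the required bound. ∎

**Lemma 2.5.** *For all $x$, $\mathfrak m(B(x,1))\le C(1+\kappa)^3$.*

*Proof.* Replace $\kappa$ by $1+\kappa$. Let $\varphi$ be a smooth, radial, nonincreasing probability density that is positive exactly on $B(0,1)$. Put $\overline W=W*\varphi$. We claim that $\overline W\le C\kappa^{4/3}$.

Since $\overline W\to\mu\le0$ at infinity, we may assume that the maximum is attained at a point $y$. There $\Delta\overline W\le0$, so $\rho*\varphi(y)\le\mathfrak n*\varphi(y)\le C\kappa$. Thus $B(y,\ell)$ is a cell for $\ell=c\kappa^{-1/3}$. By Lemma 2.4, the mean of $W$ over $B(y,\ell/2)$ is at most $C\ell^{-4}$. By Newton's theorem, this mean differs from $\overline W(y)$ by at most $C\ell^{-1}\mathfrak m*\varphi(y)$. The claim follows.

Newton's theorem now gives $W\le C\kappa^{4/3}+\mathfrak n*(|\cdot|^{-1}\mathbf 1_{B(0,1)})$. Let $\zeta$ be a cutoff equal to $1$ on $B(x,1)$ and supported in $B(x,2)$. By (2.9) and Hardy's inequality,

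$$\mathcal T(\zeta\gamma)\le C\kappa^2n_*,\qquad n_*=\sup_{x'}\int_{B(x',1)}\rho .$$

The Lieb–Thirring inequality yields $n_*^{5/3}\le C\kappa^2n_*$. ∎

Define

$$\ell(x)=\sup\{r\le1:\ r^3\mathfrak m(B(x,r))\le1\}.$$

This function is $1$-Lipschitz. From now on we consider only cells with $\ell=\ell(x_0)$. By Lemma 2.5 they satisfy $\omega\le C(1+\kappa)^3$. Put

$$\Lambda=C_0\log(2+\kappa),$$

with $C_0$ so large that $\Lambda$ exceeds $\log(2\omega)$ and any of the finitely many universal constants below. **We write $A\lesssim B$ if $A\le\Lambda^CB$ with a universal exponent $C$.**

Let $M=\ell^{-4}+\max(0,-Y(x_0))$. Lemma 2.4 and Harnack's inequality give, on $B_{1/4}$,

$$Y\le C\ell^{-4}-cM,\qquad|\nabla^jY|\le CM\ell^{-j}\quad(0\le j\le3).\tag{2.10}$$

For $p\ge1/\ell$, let $\langle x\rangle_p=(|x|^2+p^{-2})^{1/2}$ and

$$W_p=Y+\mathfrak q_0*\langle\cdot\rangle_p^{-1},\qquad V_p=\ell^{-4}+\mathfrak m_0*\langle\cdot\rangle_p^{-1},\qquad D_p=\ell^{-2}M+\mathfrak m_0*\langle\cdot\rangle_p^{-3}.$$

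We allow $p=\infty$ in $V_p$, and we write $V=V_\omega$. Note that $\ell^{-4}\le V_p\le\ell^{-4}+\omega p$, that $V_p$ increases with $p$, and that $V_p/p$ decreases. Also

$$V_p(y)\le(1+p|x-y|)V_p(x),\qquad D_p(y)\le(1+p|x-y|)^3D_p(x).\tag{2.11}$$

Differentiating the kernels and using the Cauchy–Schwarz inequality, we obtain on $B_{1/4}$

$$\begin{gathered}|\nabla V_p|^2\le CV_pD_p,\qquad|\nabla W_p|^2\le C(V_p+M)D_p,\qquad c\ell^{-2}V_p\le D_p\le p^2(V_p+M),\\ |\nabla^2V_p|+|\nabla^2W_p|+p^{-1}|\nabla^3W_p|+p^{-1}|\nabla D_p|+p^{-2}|\nabla^2D_p|\le CD_p,\\ |W_p-W_{p/2}|+p^{-1}|\nabla W_p-\nabla W_{p/2}|\le Cp^{-2}D_p.\end{gathered}\tag{2.12}$$

Hardy's inequality on balls of radius $2/p$, together with $p\,\mathfrak m_0(B(x,2/p))\le CV_p(x)$, gives

$$\int V_\infty|v|^2\le C\int V_p\big(|v|^2+p^{-2}|\nabla v|^2\big).\tag{2.13}$$

Finally, $\int_{B_1}V_p\le C\omega\ell^2$ and $\int_{B_1}V^3\lesssim\omega^3$. For $b=B(x,1/p)$,

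$$\int_{2b}V_\infty^2\le Cp^{-3}V_p(x)^2,\qquad\int_{2b}V_\infty^2V\lesssim p^{-3}V_p(x)^3\quad\text{if }p\le\omega.\tag{2.14}$$

To see this, note that the charge outside $4b$ contributes at most $CV_p(x)$ to $V_\infty$ on $2b$. The charge inside $4b$ is at most $CV_p(x)/p$. Then use Minkowski's inequality and the rearrangement bound $\int_{2b}|y-y_1|^{-2}\langle y-y_2\rangle_\omega^{-1}dy\le C\Lambda$.

**Lemma 2.6.** $\int_{B_{1/8}}\rho^2\lesssim\omega^3$.

*Proof.* Let $\delta$ be a small constant. For $x\in B_{1/8}$, define $p$ by $V_p(x)=\delta p^2$. Then $\delta^{-1/2}\ell^{-2}\le p\le C\omega$. Since $W\le CV_\infty$ on $B_{1/2}$, (2.9), (2.11) and (2.13) give

$$\mathcal T(\zeta\gamma)\le C\int(p^2\zeta^2+|\nabla\zeta|^2)\rho$$

for $\zeta$ supported in $B(x,4/p)$. Let $n_j$ be the mass of $\rho$ in $B(x,(4-2^{1-j})/p)$. The Lieb–Thirring inequality yields $n_j^{5/3}\le C4^jn_{j+1}$. As the sequence is bounded, iteration gives $n_0\le C$.

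Hence $\|\nabla(\zeta\sqrt\rho)\|^2\le\mathcal T(\zeta\gamma)\le Cp^2$ for a cutoff $\zeta$ that equals $1$ on $b=B(x,1/p)$ and is supported in $2b$. By Sobolev's inequality, and since $V\ge cp^2$ on $b$,

$$\int_b\rho^2\le Cp^3\le C\int_{b/5}V^3.$$

Vitali's covering lemma concludes the proof. ∎

*Spectral windows.* We measure the local momentum by

$$G_p=(|\nabla W_p|^2+p^2D_p)^{1/2},\qquad w_p=p^{-4}W_p^2+p^{-6}G_p^2 .$$

By (2.12),

$$w_p\le C(t+t^2),\qquad t=(V_p+M)/p^2 .\tag{2.15}$$

Suppose that $x\in B_{1/8}$, $p\ge100/\ell$ and $w_p(x)\le C$, and let $b=B(x,1/p)$. Then $D_p\le CpG_p\le Cp^4$ at $x$. By (2.11) and (2.12), on $8b$ we have $w_p\le C$, and $G_p$ is comparable to $G_p(x)$. Moreover, for $v\in H_0^1(8b)$,

$$\|(W-W_p(x))v\|\le Cp^{-1}G_p(x)\big(\|v\|+p^{-1}\|\nabla v\|\big),\qquad\int_{8b}|\nabla W|\le Cp^{-3}G_p(x).\tag{2.16}$$

Indeed, $W-W_p$ is the convolution of $\mathfrak q_0$ with $|y|^{-1}-\langle y\rangle_p^{-1}$. The $j$-th derivative of this kernel is at most $Cp^{-2}|y|^{-1-j}\langle y\rangle_p^{-2}$ for $j=0,1$. The charge in $16b$ is at most $Cp^{-3}D_p(x)$, and for the first bound we apply Hardy's inequality to it.

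Define

$$\tau_e(y)=\int|\nabla_yP_e(y,x)|^2dx,\qquad\xi(y)=\int|X(y,x)|^2dx .$$

**Lemma 2.7.** *Let $x,p,b$ be as above and let $e\le p^2$. Put $\sigma(x)=p^3\int_{8b}(\rho_e+p^{-2}\rho)$. Then*

$$\sup_b\rho_e+p\int_b\tau_e\le C\sigma(x),\qquad\sup_b\rho_e\le Cp^3,\qquad\int_{4b}\xi\le Cp^2\int_{8b}\rho\le Cp^3,\tag{2.17}$$

$$\int\frac{|P_e(y,x)|^2}{|x-y|^j}dy\le Cp^j\rho_e(x)\qquad(j=1,2).\tag{2.18}$$

*Proof.* By (2.16), $\|Wv\|\le C(p^2\|v\|+p\|\nabla v\|)$ for $v\in H^1_0(8b)$. Lemma 2.3 and $\mathfrak m(8b)\le Cp^{-3}D_p(x)\le Cp$ then give the bound on $\xi$.

For $u\in H^2$, use the same bound on $W$ with two nested cutoffs, first to estimate $\nabla u$ and then $\Delta u$. Sobolev's inequality gives

$$\sup_b|u|^2+p\int_b|\nabla u|^2\le Cp^3\int_{4b}\big(|u|^2+p^{-4}|(h+X)u|^2\big).$$

Summing over an orthonormal basis of the range of $P_e$ proves the first bound in (2.17). For a single normalized $u$ in that range, the right side is at most $Cp^3$. Since $\rho_e(y)\le2\sup_u|u(y)|^2$, the second bound follows.

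For (2.18), use $|P_e(y,x)|^2\le\rho_e(x)\rho_e(y)$ on $b$, and $\int|P_e(y,x)|^2dy=\rho_e(x)$ outside $b$. ∎

**Proposition 2.8.** *Let $\ell\le\Lambda^{-1}$, and let $e\ge\omega$ be dyadic. With $B'=B_{1/32}$,*

$$\int_{B'\cap\{V\ge e\}}\frac{\rho_e^2}{\omega V+e^2\omega^3V^{-2}}\lesssim1,\tag{2.19}$$

$$\iint_{B'\times B'}\frac{|P_e(x,y)|^2}{|x-y|}dx\,dy\lesssim e^2\ell^3.\tag{2.20}$$

*Proof.* For $y\in B'$, let $p=p(y)$ be the least dyadic number with $p\ge\sqrt e$ and $w_p(y)\le1$. It exists by (2.15), and $p\ge\ell^{-3/2}$. If $p\ge2\sqrt e$, then $1<w_{p/2}(y)\le Cw_p(y)$ by (2.12). In that case, at $y$,

$$p^2\le C(|W_p|+G_p/p),\qquad p^2\le C(V_p+M).\tag{2.21}$$

We split the $y$-integrals into three regions.

*Step 1: points with $p^2\le\Lambda^2e$.* Here $\rho_e\lesssim e^{3/2}$. The integrand in (2.19) is therefore $\lesssim\omega^{-3}V^3$. By (2.18), the $x$-integral in (2.20) is $\lesssim e^2$. Both contributions are as claimed.

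*Step 2: points with $p^2>\Lambda^2e$ and $V_p(y)<\Lambda^{-2}M$.* These points are classically forbidden, and we use an Agmon-type argument. By (2.10), $Y\le-cM$ on $B_{1/4}$ and $|W_p(y)|\ge cM$. With $w_p(y)\le1$ and (2.21), this shows that $p^2$ is comparable to $M$.

Let $L=\lceil C_1\log p\rceil$, with $C_1$ a large constant. The ratio $LV_p(y)/M$ is as small as we wish if $C_0$ is large. For $p\le\omega^2$ it is at most $CC_1\Lambda^{-1}$. For $p>\omega^2$ it is at most $CC_1p^{-1/2}\log p$, and $p\ge\Lambda$. Similarly $L/p\le\ell/100$, because $\ell\ge cp^{-1/2}$.

By (2.11), $V_p/M$ is thus small throughout $B(y,L/p)$. Apply (2.9) and (2.13) with $\Pi=\mathbf 1(h\le e)$, noting that $e\le C\Lambda^{-2}M$. For $\zeta$ supported in this ball we obtain

$$cp^2\int\zeta^2\rho_\Pi\le\int|\nabla\zeta|^2\rho_\Pi .$$

So $n_j=\int_{B(y,j/p)}\rho_\Pi$ satisfies $n_j\le C(n_{j+1}-n_j)$ for $j<L$. By (2.15) and (2.17), $\rho_e\le Cp^3$ on the ball, whence $n_L\le\omega+Cp^3\le Cp^3$. If $C_1$ is large, then $n_8\le p^{-9}$, and (2.17) gives $\rho_e(y)\le p^{-5}$. In view of (2.18), these points contribute at most $C$ to (2.19) and $C\ell^3$ to (2.20).

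*Step 3: a weight for the remaining points.* By (2.21), the remaining points are covered by sets

$$\Omega=\{y\in B':p(y)=p,\ k^2\le V_p(y)<4k^2\},$$

where $p,k$ are dyadic, $p^2>\Lambda^2e$ and $p^2+M\lesssim k^2$. Since $k^2\le\ell^{-4}+\omega p$, we have $p,k\lesssim\omega$. There are therefore $\lesssim1$ such sets. Fix one of them, and write $G=G_p$.

Let $0\le\theta\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\eta$ be a cutoff equal to $1$ on $B'$ and supported in $B_{1/16}$. Put

$$g=\eta\,\theta(w_p)\big(1-\theta(2V_p/k^2)\big),$$

and let $S$ be the $1/p$-neighbourhood of $\operatorname{supp}g$. Then $g=1$ on $\Omega$. On $S$ we have $w_p\le C$ and $V_p\ge ck^2$, and (2.12) gives

$$|\nabla g|+p^{-1}|\nabla^2g|\lesssim p^{-2}G,\qquad p^2\lesssim G\le Cp^3 .\tag{2.22}$$

The weak $L^3$ bound on $\mathfrak m_0*|\cdot|^{-1}$ gives $|S|\le C\omega^3k^{-6}$. When $k^2\le C\ell^{-4}$, use $|S|\le C\ell^3$ instead.

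We claim that $\int_SG^2\lesssim p^2\omega$. Let $\zeta=\tilde\eta\,(1-\theta(CV_p/k^2))$, with a cutoff $\tilde\eta$ supported in $B_{1/4}$, be equal to $1$ on $S$. On $\operatorname{supp}\zeta$ we have $M\lesssim V_p$. Therefore

$$\int_{\operatorname{supp}\zeta}D_p\lesssim\omega+\ell^{-2}\int_{B_1}V_p\lesssim\omega,\qquad|\nabla\zeta||\nabla W_p|\lesssim D_p .$$

Integration by parts yields

$$\int\zeta\,\frac{p^2|\nabla W_p|^2}{p^4+W_p^2}=-\int\arctan(W_p/p^2)\,\big(\zeta\Delta W_p+\nabla\zeta\cdot\nabla W_p\big)\lesssim\omega .$$

Since $|W_p|\le Cp^2$ on $S$, the claim follows. Consequently,

$$\|G+ep\|_{L^2(S)}^2\lesssim Q:=p^2(\omega+e^2\omega^3k^{-6}).\tag{2.23}$$

*Step 4: the Morawetz estimate.* Let $u_x(y)=P_e(y,x)$ and $v_x=gu_x$. Then

$$s_x:=(-\Delta-W)v_x=g(h+X)u_x-2\nabla g\cdot\nabla u_x-(\Delta g)u_x .$$

For $r>0$, let $a(y)=(|y-x|^2+r^2)^{1/2}$ and $\mathcal L=\nabla a\cdot\nabla+\frac12\Delta a$. Integration by parts gives

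$$\operatorname{Re}\langle s_x,\mathcal Lv_x\rangle=\int\nabla^2a(\nabla\bar v_x,\nabla v_x)-\frac14\int\Delta^2a\,|v_x|^2+\frac12\int\nabla a\cdot\nabla W\,|v_x|^2 .$$

Here $\nabla^2a\ge r^2a^{-3}$, $-\Delta^2a=15r^4a^{-7}$, $|\nabla a|\le1$ and $|\Delta a|\le3/|x-y|$.

We now integrate in $x$. Put $t=\tau_e+p^2\rho_e$ and $\tilde g=g+p^{-3}G$. By (2.18) and (2.22), for $y\in\operatorname{supp}g$,

$$\int|s_x(y)|^2dx\lesssim g^2(e^2\rho_e+\xi)+p^{-4}G^2t,\qquad\int|\mathcal Lv_x(y)|^2dx\lesssim\tilde g^2t .\tag{2.24}$$

Using $\tilde g\le C$ and $1\lesssim p^{-2}G$, we obtain for every $r>0$

$$\iint_{|x-y|\le r}\Big(\frac{|\nabla v_x(y)|^2}r+\frac{|v_x(y)|^2}{r^3}\Big)\lesssim\mathcal R:=\int_{\operatorname{supp}g}\Big(\xi+\tilde g|\nabla W|\rho_e+\tilde g\,p^{-2}(G+ep)\,t\Big).\tag{2.25}$$

Letting $r\to0$, Fatou's lemma gives $\|g\rho_e\|^2\lesssim\mathcal R$.

For $\Phi\ge0$ we have $\int_{\operatorname{supp}g}\Phi\le Cp^3\int_Sdx\int_{B(x,1/p)}\Phi$. On $B(x,1/p)$ we have $\tilde g\lesssim\tilde g(x)$ and $G\le CG(x)$. Thus (2.16) and (2.17) give

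$$\mathcal R\lesssim p^2\omega+\int_S(G+ep)\,\tilde g\,\sigma\lesssim Q+Q^{1/2}\|\tilde g\sigma\|_{L^2(S)} .$$

For $x\in S$, (2.17) gives $\sigma(x)\le Cp^3$. Also $|g-g(x)|\lesssim p^{-3}G(x)$ on $B(x,8/p)$. Hence

$$\tilde g\sigma(x)\lesssim p^3\int_{B(x,8/p)}g\rho_e+G(x)+p\int_{B(x,8/p)}\rho .$$

The last term has squared $L^2(S)$ norm at most $C\omega$, because $\int_{B(x,8/p)}\rho\le Cp$. So $\|\tilde g\sigma\|_{L^2(S)}^2\lesssim\|g\rho_e\|^2+Q\lesssim\mathcal R+Q$. All these quantities are finite, and we conclude that

$$\mathcal R+\|\tilde g\sigma\|_{L^2(S)}^2\lesssim Q.\tag{2.26}$$

*Step 5: conclusion on $\Omega$.* Let $x$ be within $1/p$ of $\Omega$, and let $b=B(x,1/p)$. Then $1\lesssim\tilde g(x)$ by (2.22), and $k^2\lesssim V$ on $b$. By (2.14),

$$p^3\int_b\frac1{\omega V+e^2\omega^3V^{-2}}\lesssim\min\Big(\frac1{\omega k^2},\frac{k^4}{e^2\omega^3}\Big)\lesssim\frac1Q .$$

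Since $\sup_b\rho_e\le C\sigma(x)$, integration in $x$ and (2.26) prove (2.19) on $\Omega$.

For (2.20), we show that for $0<r\le2\ell$

$$\frac{p^2}r\int_\Omega dy\int_{|x-y|\le r}|P_e(x,y)|^2dx\lesssim Q\min(1,p^2r^2).\tag{2.27}$$

For $r\le1/p$ this is contained in (2.25).

For $r>1/p$, take $y_0\in\Omega$ and $b=B(y_0,1/p)$. Let $\zeta$ be a cutoff supported in $b$ and equal to $1$ on $b/2$. Test the equation for $v_x$ against $\zeta^2v_x$. With (2.16), and writing $\|\cdot\|_b$ for the $L^2(b)$ norm,

$$|W_p(y_0)|\|\zeta v_x\|^2\le\|\nabla v_x\|_b^2+C\|\zeta v_x\|\big(p\|\nabla v_x\|_b+\|s_x\|_b+p^{-1}G(y_0)\|v_x\|_b\big).$$

The first inequality in (2.21) then gives

$$p^2\int_{b/2}|v_x|^2\le C\int_b\big(|\nabla v_x|^2+p^{-2}|s_x|^2+p^{-4}G^2|v_x|^2\big).$$

Cover $\Omega$ by such balls $b/2$, with the balls $b$ having bounded overlap. Summing over those that meet $B(x,r)$,

$$\frac{p^2}r\int_{\Omega\cap B(x,r)}|u_x|^2\le\frac Cr\int_{B(x,3r)}|\nabla v_x|^2+\frac Cp\int\big(|s_x|^2+p^{-2}G^2|v_x|^2\big).$$

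Integrate in $x$. The first term is $\lesssim Q$ by (2.25) and (2.26). By (2.24), (2.17) and $e\le p^2$, the second is

$$\lesssim p\,\omega+\int_S(ep\,\tilde g\sigma+G^2)\lesssim Q.$$

This proves (2.27).

Summing (2.27) over dyadic $r$ bounds the contribution of $\Omega$ to (2.20) by $\Lambda^CQ/p^2$. Finally $Q/p^2\le Ce^2\ell^3$, since $k\ge c\ell^{-2}$ and $e\ge\omega$. ∎

*The commutator estimate.* We have $V\le2\omega^2$, so only $\lesssim1$ dyadic values of $e$ occur in (2.19). By that bound and Lemma 2.6, in a cell with $\ell\le\Lambda^{-1}$ there is a function $f\ge0$, supported in $B'$ and with $\|f\|_{L^2}\lesssim1$, such that on $B'$

$$\rho\le\omega^{3/2}f,\qquad\rho_e\le\omega^{1/2}\big(e\omega V^{-1}+V^{1/2}\big)f\quad\text{whenever }\omega\le e\le V.\tag{2.28}$$

**Proposition 2.9.** *Let $\ell\le\Lambda^{-1}$, $z\in B_{1/200}$ and $\omega^{-1}\le r\le\ell/100$. Put*

$$B=B(z,r),\qquad k^2=V_{1/r}(z),\qquad F^2=r^{-3}\int_{2B}f^2 .$$

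*Let $\chi$ be real and supported in $B$, with $|\nabla^j\chi|\le Cr^{-j}$ for $j\le2$. Let $e_0$ be dyadic with $\omega\le e_0\le\min(2k/r,\ell^{-4}/8)$, and define $\beta$ by (2.8). Then*

$$\|\beta\|_{\rm HS}^2+\|\gamma^\perp\chi\gamma\|_{\rm HS}^2\lesssim r^2F\omega^{3/2}k^{-1},\tag{2.29}$$

$$\|\widehat\beta\Psi\|^2\lesssim r^3F\omega^{1/2}\big(\omega k^{-2}+ke_0^{-1}\big)\,\mathsf E(B).\tag{2.30}$$

*Proof.* We have $\ell^{-4}\le k^2\le2\omega/r$. Let $e_1$ be the largest dyadic number not exceeding $\inf_{2B}V$. By (2.11) and (2.14), $e_1$ is comparable to $k^2$. Also $e_1\ge4e_0$. Put

$$n_e=r^3F\omega^{1/2}(e\omega k^{-2}+k).$$

For $e_0\le e\le e_1$, (2.28), (2.14) and the Cauchy–Schwarz inequality give

$$\int_{2B}(k^2+V_\infty)\rho_e\lesssim k^2n_e,\qquad\int_{2B}(k^2+V_\infty)\rho\lesssim k^2r^3F\omega^{3/2}\le Ck^2n_{e_1}.\tag{2.31}$$

The operator $\beta$ is the sum of the pieces

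$$\mathbf 1(-e\le h\le e_0)\,\chi\,P_e^+,\qquad P_e^-\,\chi\,\mathbf 1(-e_0\le h\le e/2)\qquad(e_0<e\le e_1)$$

and of two more pieces, to which we assign $e=e_1$:

$$\mathbf 1(h\le e_0)\,\chi\,\mathbf 1(h>e_1),\qquad\mathbf 1(h<-e_1)\,\chi\,\mathbf 1(-e_0\le h\le e_1).$$

There are $\lesssim1$ pieces. Each has the form $\Pi'\chi\Pi''$, where $\Pi''$ is a sum of positive shells, or $\Pi''\chi\Pi'$, where $\Pi''$ is a sum of negative shells. These shells have index at least $e$. By (2.31),

$$\int_{2B}(k^2+V_\infty)\rho_{\Pi'}\lesssim k^2n_e .$$

Apply (2.7) with $S=\mathbf 1_B\Pi''$, and then (2.6). The squared norm of each piece of $\widehat\beta\Psi$ is $\lesssim n_ee^{-1}\mathsf E(B)$. This proves (2.30).

We next claim that

$$\|\Pi'\chi\Pi''\|_{\rm HS}^2\lesssim n_e\min\big(1,k^2(re)^{-2}\big).\tag{2.32}$$

The bound by $n_e$ is clear, so assume $e>4k/r$. Then $e\ge4e_0$, and $kr\ge c$ because $e\le Ck^2$. The spectrum of $h$ on the range of $\Pi''$ lies on one side of its spectrum on the range of $\Pi'$, at distance at least $e/4$. Integrating the derivative of $\exp(\pm th)\Pi'\chi\Pi''\exp(\mp th)$ over $t>0$, with the appropriate sign, gives

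$$\|\Pi'\chi\Pi''\|_{\rm HS}\le\frac4e\big(\|[\Delta,\chi]\Pi'\|_{\rm HS}+\|[X,\chi]\|_{\rm HS}\big).$$

The kernel of $[X,\chi]$ is bounded by $Cr^{-1}|\gamma(x,y)|(\mathbf 1_B(x)+\mathbf 1_B(y))$. Its squared norm is thus at most $Cr^{-2}\int_B\rho\lesssim r^{-2}k^2n_e$.

Let $\zeta$ be a cutoff equal to $1$ on $B$ and supported in $2B$. By (2.9), (2.31) and $W\le CV_\infty$, first $\mathcal T(\zeta\gamma)\lesssim k^2r^3F\omega^{3/2}$, and then $\mathcal T(\zeta\Pi')\lesssim k^2n_e$. Therefore

$$\|[\Delta,\chi]\Pi'\|_{\rm HS}^2\le Cr^{-2}\mathcal T(\zeta\Pi')+Cr^{-4}\int_B\rho_{\Pi'}\lesssim r^{-2}k^2n_e,$$

and (2.32) follows.

The right side of (2.32) is at most $r^2F\omega^{1/2}(\omega/k+kr)\le3r^2F\omega^{3/2}/k$. The same bound, up to a constant, holds for $n_{e_0}$. Since $\gamma^\perp\chi\gamma=\gamma^\perp(\beta^*+\Pi_0\chi\Pi_0)\gamma$, we obtain (2.29). ∎

## 3 Proof of Theorem 1.1

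Since $\ell(\cdot)$ is $1$-Lipschitz, Vitali's lemma gives cells $B(x_i,\ell_i)$, with $\ell_i=\ell(x_i)$, and a partition of $\mathbb R^3$ into measurable sets $Q_i\subset B(x_i,\ell_i/200)$. The balls $B(x_i,\ell_i/2)$ have bounded overlap. Put $\omega_i=\ell_i^{-3}$ and $B_i'=B(x_i,\ell_i/32)$.

Let $m\ge1$ be a constant, to be fixed at the end. The exponents hidden in $\lesssim$ do not depend on $m$. Call a cell *dense* if $\ell_i\le\Lambda^{-2m}$, and *sparse* otherwise.

The closure of a dense cell carries $\mathfrak m$-mass at least $\omega_i$. Cells of comparable radii have bounded overlap, and $\lesssim1$ dyadic sizes occur. Hence

$$\sum_{\rm dense}\omega_i\lesssim\mathfrak m(\mathbb R^3)\le2Z.\tag{3.1}$$

In a dense cell, choose a dyadic $e_0\in[\Lambda^m\omega_i,2\Lambda^m\omega_i)$. Then $e_0\le\ell_i^{-4}/8$. For $z\in Q_i$ we split the $r$-integral in (2.4) at $r_i=\Lambda^{-m}\ell_i$ and, if the cell is dense, also at $\omega_i^{-1}$. We omit the index $i$ when working in one cell.

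*Large radii: $r>r_i$.* We use Lemma 2.2(2). If $\chi_{r,z}(x)\ne0$, the Lipschitz property gives $r\ge c\Lambda^{-m}\ell(x)$. Integrating over this range of $(r,z)$, we obtain

$$\int d\nu\int\chi_{r,z}^2\rho_{\mathcal G}\le C\Lambda^m\sum_i\ell_i^{-1}\int_{Q_i}\rho_{\mathcal G}.\tag{3.2}$$

Since $2\|\gamma^\perp\chi\gamma\|_{\rm HS}^2=\iint|\gamma(x,y)|^2(\chi(x)-\chi(y))^2$, we also obtain

$$\int d\nu\,\|\gamma^\perp\chi_{r,z}\gamma\|_{\rm HS}^2\le C\Lambda^{3m}\sum_i\ell_i^{-1}\int_{Q_i}dx\int dy\,|\gamma(x,y)|^2\min\Big(1,\frac{|x-y|^2}{\ell_i^2}\Big).\tag{3.3}$$

The sparse cells contribute at most $\Lambda^{Cm}N$ to both sums.

In a dense cell, (2.6) and (2.28) give

$$\int_Q\rho_{\mathcal G}\le2\int_Q\rho_{e_0}+Ce_0^{-1}\mathsf E(Q),\qquad\int_Q\rho_{e_0}\lesssim\Lambda^m\ell^{-2}.$$

Its contribution to (3.2) is therefore at most $\Lambda^{Cm}\omega+C\ell^2\mathsf E(Q)$.

For (3.3), let $\eta_0$ be a cutoff equal to $1$ on $B_{1/200}$ and supported in $B_{1/100}$. For $j=1,2,3$ let $\eta_j(x)=\eta_0(x)(x-x_i)_j/\ell$. For $x\in Q$ and all $y$,

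$$\min(1,|x-y|^2/\ell^2)\le C\sum_{j=0}^3(\eta_j(x)-\eta_j(y))^2 .$$

Apply (2.29) with $z=x_i$, $r=\ell/100$, and a dyadic window in $[\omega,2\omega)$. Since $F\lesssim r^{-3/2}$ and $k\ge\ell^{-2}$, we get $\|\gamma^\perp\eta_j\gamma\|_{\rm HS}^2\lesssim\ell^{-2}$. So the cell contributes at most $\Lambda^{Cm}\omega$ to (3.3).

By (3.1), the large radii contribute to $\int\mathcal I\,d\nu$ at least

$$-\Lambda^{Cm}Z-C\Lambda^{-4m}\,\mathsf E(\mathbb R^3).\tag{3.4}$$

*Small radii: $r\le r_i$ in sparse cells, and $r\le\omega_i^{-1}$ in dense cells.* By Lemma 2.2(1) and (2.1), a cell contributes at least $-2\int U\rho_\Gamma$, where

$$U=\mathbf 1_{B'}\,(\mathbf 1_{B'}\rho)*\big(|\cdot|^{-1}\mathbf 1_{B(0,2s)}\big)$$

and $s$ is the upper limit for $r$.

In a sparse cell, Lemma 2.6 gives $U\lesssim\ell^{1/2}\omega^{3/2}=\ell^{-4}\le\Lambda^{8m}$. By bounded overlap, these cells cost at most $\Lambda^{Cm}N$ in total.

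In a dense cell, Lemma 2.6 gives $\|U\|_{L^2}\lesssim\omega^{-1/2}$ and $\|U\|_{L^\infty}\lesssim\omega$. By (2.28), $\|\rho+\rho_{e_0}\|_{L^2(B')}\lesssim\omega^{3/2}$. Moreover,

$$\rho_\Gamma\le2(\rho+\rho_{e_0})+2\rho_{\Pi_+\mathcal G\Pi_+}.$$

By (2.6), $\int U\rho_\Gamma\lesssim\omega+\Lambda^{-m}\mathsf E(B')$. The small radii thus contribute at least

$$-\Lambda^{Cm}Z-\Lambda^{C-m}\,\mathsf E(\mathbb R^3).\tag{3.5}$$

*Intermediate radii: $\omega_i^{-1}<r\le r_i$ in dense cells.* We use Lemma 2.2(3) with $B=B(z,r)$. Proposition 2.9 applies, since $k/r\ge\Lambda^m\omega$. By (2.1) and (2.20),

$$\int J\,d\nu\lesssim e_0^2\ell^3\le4\Lambda^{2m}\omega .$$

Since $\int_Q\mathsf E(B(z,r))\,dz\le Cr^3\mathsf E(B')$, we have

$$\int e_0^{-1}\mathsf E(B)\,d\nu\le C\Lambda^{-m}\mathsf E(B'),\qquad\int r\,\mathsf E(B)\,d\nu\lesssim\mathsf E(B').\tag{3.6}$$

Let $\mathcal D=r^3F\omega^{1/2}(\omega k^{-2}+ke_0^{-1})$. The bounds $F\lesssim r^{-3/2}$ and $\ell^{-4}\le k^2\le2\omega/r$ give

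$$\mathcal D/r\lesssim(r/\ell)^{1/2}+\omega/e_0\le2\Lambda^{-m/2}.$$

Therefore (2.29), (2.30) and Young's inequality yield

$$\begin{aligned}\|\widehat\beta\Psi\|^2+\|\beta\|_{\rm HS}\|\widehat\beta\Psi\|&\lesssim\Lambda^{-m/2}r\,\mathsf E(B)+\Lambda^{m/2}r^{-1}\mathcal D\,\|\beta\|_{\rm HS}^2\\&\lesssim\Lambda^{-m/2}r\,\mathsf E(B)+\Lambda^{m/2}r^4F^2\omega^2\big(\omega k^{-3}+e_0^{-1}\big).\end{aligned}$$

The last bracket is at most $2/\omega$. The factor $r^4$ reduces the singularity of $\nu$ to $dr/r$, and $\int F^2dz\le C\|f\|_{L^2}^2\lesssim1$. The last term thus integrates to $\lesssim\Lambda^{m/2}\omega$. By (3.1), (3.6) and bounded overlap, the intermediate radii contribute at least

$$-\Lambda^{Cm}Z-\Lambda^{C-m/2}\,\mathsf E(\mathbb R^3).\tag{3.7}$$

Insert (3.4), (3.5) and (3.7) in (2.4), and use (2.5). We obtain

$$\langle H_N\rangle-E_N^{\rm HF}\ge\big(1-\Lambda^{C-m/2}\big)\operatorname{tr}|h|\mathcal G-\Lambda^{Cm}Z,$$

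with $C$ independent of $m$. Fixing a universal $m\ge2C+2$ proves (1.2). Taking the infimum over $\Psi$ gives (1.3). ∎

## 4 Molecules, crystals and continuous backgrounds

*Molecules.* The nuclear repulsion is the same in both theories, and $\kappa\le Z$. The exact and the Hartree–Fock potential energy surfaces therefore differ by at most $CZ\log^C(2+Z)$, uniformly over all configurations. This includes configurations in which nuclei coalesce.

If $\Psi$ is a ground state, (1.2) also bounds $\operatorname{tr}|h|\mathcal G$ by the same quantity. The expected number of excited electrons and holes at distance more than $e$ from the Fermi level is thus at most $Ce^{-1}Z\log^C(2+Z)$.

*Crystals.* Suppose that all charges are at most $z$ and that the nuclei are at mutual distance at least $s$. Then $\kappa\le Cz(1+s^{-3})$. For a neutral sample of any size and shape,

$$0\le\frac{E_N^{\rm HF}-E_N}N\le C\log^C\big(2+z+zs^{-3}\big).$$

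The bound passes to the thermodynamic limit. It covers the Thomas–Fermi scaling $s\sim z^{-1/3}$ and every stronger compression, and it needs no periodicity.

*Continuous backgrounds.* Inequality (1.3) remains true when $\mathfrak n$ is any finite, compactly supported, positive measure of mass $Z$. To see this, partition space into cubes of side $\varepsilon\le1$, and move the mass of each cube to its centre. This increases $\kappa$ by at most a universal factor. Since

$$\big\||\cdot-y|^{-1}-|\cdot-y'|^{-1}\big\|_{L^2}\le C|y-y'|^{1/2},$$

the external potential changes by at most $CZ\varepsilon^{1/2}$ in $L^2$. For fixed $N$, both $E_N$ and $E_N^{\rm HF}$ therefore converge as $\varepsilon\to0$.

In particular, for a neutral electron gas in any background of density at most $\varrho$, homogeneous or not, the correlation energy per electron is at most $C\log^C(2+\varrho)$.
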